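\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=30mm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\Def}{def}
\DeclareMathOperator{\PHT}{PHT}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Relation gaps and the stable D2 problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A D2 complex becomes homotopy equivalent to a finite $2$-complex after wedging with sufficiently many $2$-spheres. We show that the number of spheres required can be any non-negative integer, and that the same holds for the relation gap of a finite presentation. The proof rests on a curvature inequality for $2$-complexes with vertex groups. We also use this inequality to prove a sharp Freiheitssatz for arbitrary free products: if $b$ relations are imposed, then all but at most $2b$ of the factors embed in the quotient, and all but at most $b$ if the factors are torsion-free.
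\end{abstract}

\maketitle

\section{Introduction}

A \textit{D2 complex} is a finite connected CW-complex $X$ of dimension at most three for which $\partial_3 : C_3(\wt X) \to C_2(\wt X)$ is split injective. Wall's D2 problem \cite{Wa65} asks whether every D2 complex is homotopy equivalent to a finite $2$-complex. This governs how far the homotopy classification of $2$-complexes can be reduced to algebra. The tree $\PHT(G,2)$ of polarised homotopy types of finite $2$-complexes embeds in the tree $\Alg(G,2)$ of algebraic $2$-complexes over $\Z G$, and the two agree precisely when the problem has a positive answer for $G$ \cite[Proposition 5.1]{Ni24}. The answer is always positive after stabilisation: $X \vee mS^2$ is homotopy equivalent to a finite $2$-complex for $m$ sufficiently large \cite{Co78}.

There is a parallel problem in group theory, due to Gruenberg \cite{Gr76}. For a finite presentation $G = F/R$, let $d_F(R)$ be the least number of normal generators of $R$ and let $d_G(R^{\ab})$ be the least number of generators of the $\Z G$-module $R/[R,R]$. The difference $d_F(R) - d_G(R^{\ab})$ is the \textit{relation gap}, and the problem asks whether it can be non-zero.

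Both problems were settled in 2026. The first counterexample to the D2 problem was given by OpenAI \cite{OA26a}. Bartholdi--Bridson--Mikhailov--Nicholson \cite{BBMN26} found presentations with relation gap one, and further examples are due to Ivanov \cite{Iv26}. These arguments show either that some second homology group is non-zero or that one relator is not enough, and so they detect a single missing sphere or relator. This leaves open whether algebra gives the right answer up to a bounded error. It does so for commutative rings, where a finitely generated ideal $I$ needs at most one more generator than $I/I^2$. The number of spheres required was studied by Ji--Ye \cite{JY18}, and free products were proposed as a source of relation gaps by Bridson--Tweedale \cite{BT07} and Gruenberg--Linnell \cite{GL08}.

The aim of this article is to show that the error is unbounded in both problems.

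\subsection{Main results}

The \textit{deficiency} $\Def(G)$ is the maximum, over all finite presentations of $G$, of the number of generators minus the number of relators.

\begin{mainthm} \label{thm:A}
Let $k \ge 1$, let $n_1, \dots, n_k \ge 2$ be pairwise coprime and let
\[ G = (C_{n_1} \times \Z) * \cdots * (C_{n_k} \times \Z) = \langle a_1, t_1, \dots, a_k, t_k \mid a_j^{n_j}, \ [t_j,a_j] \ (1 \le j \le k) \rangle = F/R. \]
Then $\Def(G) = 0$, $d_F(R) = 2k$ and $d_G(R^{\ab}) = k+1$. In particular, every non-negative integer is the relation gap of a finite presentation.
\end{mainthm}

\begin{mainthm} \label{thm:B}
For every $r \ge 0$, there is a {\normalfont D2} complex $X$ such that $X \vee mS^2$ is homotopy equivalent to a finite $2$-complex if and only if $m \ge r$.
\end{mainthm}

\begin{remark}
(a) The value of $d_G(R^{\ab})$ is known (see \cite{GL08}), and the content of Theorem \ref{thm:A} is the bound on the deficiency. The case $k=2$ goes back to a question of Epstein \cite{Ep61} and can be deduced from the obstruction in \cite{OA26a}. Note that deficiency is not additive under free products in general \cite{HLM85}.

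\noindent (b) For $G$ as in Theorem \ref{thm:A}, the image of $\PHT(G,2)$ misses the lowest $k-1$ levels of $\Alg(G,2)$ entirely.

\noindent (c) Our groups are infinite. We do not resolve either problem for finite groups.
\end{remark}

\subsection{Relations in free products}

Behind Theorem \ref{thm:A} is the principle that one relator cannot serve many free factors at once. Our methods also prove this principle in the following form, with no hypothesis on the factors.

\begin{mainthm} \label{thm:C}
Let $G$ be the quotient of a free product $A_1 * \cdots * A_k$ by the normal closure of $b$ elements. Then at most $2b$ of the maps $A_j \to G$ fail to be injective. If the $A_j$ are torsion-free, then at most $b$ of them fail to be injective.

In particular, a free product of $k$ non-trivial groups needs at least $k/2$ normal generators, and at least $k$ if the factors are torsion-free.
\end{mainthm}

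Both bounds are sharp, since one relator kills $C_p * C_q$ for $p$, $q$ coprime and one relator kills $\Z$. When the $A_j$ are infinite cyclic, Theorem \ref{thm:C} follows from a theorem of Romanovski\u{\i} \cite{Ro77}. For $b=1$, earlier results include the Freiheitssatz for locally indicable factors \cite{Ho81}, Howie's proof of the Scott--Wiegold conjecture on three cyclic factors \cite{Ho02}, and the theorem of Chen--Lodha on two left-orderable factors \cite{CL25}. We refer to the last two articles for the history of the problem.

\subsection{Overview of the proof}

Suppose a $2$-complex $B$ maps combinatorially to a $2$-complex $X$, and let $X_i$ consist of the faces which are covered at least $i$ times. We show that, after simplifying $X$ by two kinds of homotopy equivalence, $\chi(B)$ is at most the sum of the Euler characteristics of the $X_i$, with their vertices suitably separated. If $\chi(B)>0$, this locates a subcomplex of positive Euler characteristic, which can then be collapsed. To repeat the argument we have to remember what was collapsed, and so we allow groups at the vertices.

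The framework is set up in Section \ref{s:orbi}. The local part of the inequality is proved in Section \ref{s:order} and the global part in Section \ref{s:curv}. We bound deficiencies in Section \ref{s:def}, prove Theorem \ref{thm:C} in Section \ref{s:frei}, and deduce Theorems \ref{thm:A} and \ref{thm:B} in Section \ref{s:example}. The general viewpoint owes much to the theory of non-positive immersions (see \cite{Wi22}), and the local count is in the spirit of Klyachko's lemma \cite{Kl93}.

\subsection*{Conventions}

Graphs may have multiple edges. The reverse of an oriented edge $e$ is $\bar e$, and a \textit{half-edge} at $v$ is an oriented edge starting at $v$. We write $b_i$ for rational Betti numbers, and set $1/|A| = 0$ if $A$ is an infinite group.

\section{Complexes with vertex groups} \label{s:orbi}

\subsection{Preliminaries}

Consider a finite connected graph with a countable group $A_v$ at each vertex $v$, viewed as a graph of groups with trivial edge groups. An \textit{orbicomplex} $X$ is such a graph together with a finite set of \textit{faces} $\sigma$, each equipped with an element $r_\sigma$, up to conjugacy, of the fundamental group $F(X)$ of the graph of groups. Thus $F(X)$ is the free product of the $A_v$ and a free group. Let $\pi_1(X)$ be its quotient by the normal closure of the $r_\sigma$.

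We represent $r_\sigma$ by a cyclic word $e_1 a_1 \cdots e_\ell a_\ell$, where $e_1 \cdots e_\ell$ is a closed edge path and $a_j$ lies in the group at the end of $e_j$. Words are taken to be reduced, i.e. to have no cyclic subword $e\,1\,\bar e$. If $r_\sigma$ is conjugate into a vertex group, then the word is just an element of that group and $\sigma$ is \textit{degenerate}. The occurrences of $e$ or $\bar e$ in these words are the \textit{sides} of $e$. An occurrence of a cyclic subword $eae'$ is a \textit{corner} from the half-edge $\bar e$ to the half-edge $e'$, with \textit{coefficient} $a$. Forgetting the groups gives a finite $2$-complex $|X|$, and we write $\chi(X)$ and $b_i(X)$ for its Euler characteristic and Betti numbers.

The \textit{link} $\Lk(v)$ is the graph with a vertex $(b,e)$ for each $b \in A_v$ and each half-edge $e$ at $v$, and with an edge from $(b,\bar e)$ to $(ba,e')$ for each $b \in A_v$ and each corner $eae'$ at $v$. The group $A_v$ acts freely on it from the left, and it has no loops since the words are reduced. The edges at $(b,e)$ correspond bijectively to the sides of $e$. Substituting $ae$ for a half-edge $e$ in all words gives an isomorphic orbicomplex in which $(b,e)$ is renamed $(ba,e)$. We call this a \textit{change of coordinates}.

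We will often modify $X$ as follows. Let $Y \subseteq X$ be a connected subcomplex and let $\Theta$ be an orbicomplex with no faces. Suppose we have a map from the $1$-skeleton of $Y$ to $\Theta$ which sends vertices to vertices, vertex groups homomorphically to vertex groups and edges to paths with coefficients, and which kills $r_\sigma$ for each face $\sigma$ of $Y$. To \textit{replace $Y$ by $\Theta$}, we delete $Y$, attach the remaining edges to $\Theta$ using this map, and rewrite the remaining words. The result $X'$ satisfies
\begin{equation} \label{eq:replace}
\chi(X') = \chi(X) - \chi(Y) + \chi(\Theta).
\end{equation}
There is a homomorphism $F(X) \to F(X')$ which kills the relators of $Y$ and sends the other relators to those of $X'$.

\subsection{Weights and pieces}

A \textit{weighting} $d$ of $X$ assigns an integer $d(\sigma) \ge 0$ to each face. For $i \ge 1$, let $X_i$ consist of the non-degenerate faces of weight at least $i$ and the edges which they traverse. Let $\Lk_i(v) \subseteq \Lk(v)$ be the subgraph given by the half-edges and corners of $X_i$.

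Let $f_i$ be the number of faces of weight at least $i$, and let
\[ s_i = \sum_{e \text{ an edge of } X_i} \bigl( \#\{\text{sides of $e$ in $X_i$}\} - 1 \bigr). \]
The \textit{complexity} of $(X,d)$ is the sequence of pairs $(f_i,s_i)$. We compare two complexities lexicographically at the largest $i$ where they differ, which gives a well-ordering. Lowering a weight decreases the complexity.

Each $A_v$-orbit of components of $\Lk_i(v)$ determines a set of half-edges at $v$. These sets partition the half-edges of $X_i$ at $v$, and each corner of $X_i$ joins half-edges in the same set. We can therefore form a $2$-complex from the edges and faces of $X_i$ by giving each set its own vertex. Its connected components are the \textit{pieces of level $i$}.

For each vertex of a piece $D$, choose a component $c$ in the corresponding orbit and let $A_c \le A_v$ be its stabiliser. Note that $c$ is finite if and only if $A_c$ is finite. Change coordinates so that $(1,e) \in c$ for every half-edge $e$ at this vertex. The coefficients of its corners then lie in $A_c$, and so $D$ is an orbicomplex with vertex groups $A_c$. We also regard a degenerate face $\sigma$ of positive weight as a piece, of level $d(\sigma)$, with one vertex and vertex group $\langle r_\sigma \rangle$.

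A vertex of $D$ is \textit{singular} if $A_c \ne 1$. The \textit{curvature} of $D$ is
\[ \kappa(D) = \sum_c \frac{1}{|A_c|} - \#\{\text{edges}\} + \#\{\text{faces}\} = \chi(D) - \sum_c \Bigl(1 - \frac{1}{|A_c|}\Bigr). \]
The second expression gives the following.

\begin{lemma} \label{lemma:count}
Let $D$ be a piece with $\kappa(D) > 0$ and $m$ singular vertices, and let $\beta = \chi(D)-1$. Then $\beta \ge 0$ and $m \le 2\beta+1$. If the vertex groups are torsion-free, then $m \le \beta$.
\end{lemma}

The map $D \to X$ is injective except possibly on vertices. Suppose all corners of $D$ at a vertex $c$ over $v$ have trivial coefficient. We can then \textit{detach} $c$ by moving its half-edges (or its degenerate face) to a new vertex with trivial group, joined to $v$ by a new edge. This changes neither $F(X)$ nor the homotopy type of $|X|$, and only faces of weight less than the level of $D$ traverse the new edge. We write $\bar D$ for the image of $D$ after all of its non-singular vertices have been detached.

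\begin{lemma} \label{lemma:crush}
Let $D$ be a piece. Replacing $\bar D$ by $\Theta$, using a map which is injective on vertex groups, gives a weighted orbicomplex of smaller complexity than $(X,d)$.
\end{lemma}

\begin{proof}
Let $D$ have level $i$. A face of weight at least $i$ which is not in $D$ shares no edge with $D$, so it keeps its edge path and its word remains reduced. Hence neither $f_j$ nor $s_j$ increases for $j \ge i$, and $f_i$ decreases.
\end{proof}

\section{Orderings of links} \label{s:order}

Throughout this section, $A$ is a countable group which acts freely, with finitely many orbits of vertices and edges, on a graph $\Gamma_1$ without loops. Let $\Gamma_1 \supseteq \Gamma_2 \supseteq \cdots$ be invariant subgraphs which have no isolated vertices and are eventually empty. We assume:
\begin{itemize}
\item[$(*)$] If $c$ is a component of some $\Gamma_i$ and $h$ is a vertex of $c$, then $c - h$ is connected or has only infinite components.
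\end{itemize}

A \textit{labelling} is an injective real-valued function on a set of vertices. A labelled vertex is \textit{$i$-regular} if, among its neighbours in $\Gamma_i$, there is one with a smaller label and one with a larger label.

\begin{prop} \label{prop:order}
For each $\varepsilon > 0$, there is a random labelling of all vertices of $\Gamma_1$, with $A$-invariant law, such that for all $i$:
\begin{enumerate}[\normalfont (i)]
\item Each finite component of $\Gamma_i$ has exactly two vertices which are not $i$-regular.
\item Each vertex in an infinite component of $\Gamma_i$ is $i$-regular with probability at least $1-\varepsilon$.
\end{enumerate}
\end{prop}

For a single finite graph, this is the $st$-numbering of Lempel--Even--Cederbaum \cite{LEC67}. We will adapt the usual construction by ears so that it treats all levels at once.

Let $c$ be a finite component of $\Gamma_i$ and let $x \ne y$ be vertices of $c$. A \textit{filling of $c$ from $x$ to $y$} is defined by descending induction on $i$. It is a labelling of $c$ in which $x$ is least, $y$ is greatest, every other vertex is $i$-regular, and each component of $\Gamma_{i+1}$ in $c$ is labelled by a filling. This depends only on the order of the labels. So, if a filling exists, then the labels of $x$ and $y$ can be any increasing pair of numbers.

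Now let $c$ be any component of $\Gamma_i$. Partition its vertices into \textit{clusters}, namely the components of $\Gamma_{i+1}$ in $c$ and the remaining single vertices. Let $c^+$ be obtained from $c$ by joining every two vertices which lie in the same finite cluster. A labelling of part of $c$ is \textit{admissible} if every infinite cluster is fully labelled, and every finite cluster is either labelled by a filling or has at most one labelled vertex. A cluster is \textit{open} if it has an unlabelled vertex.

An \textit{ear} is an embedded path $x_0, \dots, x_r$ in $c^+$, with $r \ge 2$, such that $x_0$ and $x_r$ are its only labelled vertices and each open cluster contains at most two vertices which are labelled or lie on the path.

\begin{lemma} \label{lemma:ear}
Suppose an admissible labelling of $c$ has both labelled and unlabelled vertices and that, for each labelled $x$, every component of $c-x$ contains a labelled vertex. Then there is an ear.
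\end{lemma}

\begin{proof}
Choose a labelled vertex $x$ with an unlabelled neighbour $y$. If the cluster of $x$ is open, let $Y$ be the set of its other vertices. Otherwise let $Y = \{y\}$. Take a shortest path in $c^+ - x$ from $Y$ to a labelled vertex.

This path contains only one vertex of $Y$. Since finite clusters are complete in $c^+$, it meets each of them in at most two vertices. If an open cluster contains a labelled vertex other than $x$, then any unlabelled vertex of that cluster on the path must be the penultimate vertex. We therefore obtain an ear by adding $x$ at the start.
\end{proof}

Suppose fillings exist between any two vertices of any finite component of $\Gamma_{i+1}$. We can then \textit{use} an ear as follows. Label $x_1, \dots, x_{r-1}$ so that the labels along the ear are monotone. Then, in each previously open cluster which now has two labelled vertices, extend these two labels to a filling. The result is admissible.

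Furthermore, every newly labelled vertex is $i$-regular. This is clear for the vertices which are not on the ear. If $0<j<r$, then $x_{j \pm 1}$ is either a neighbour of $x_j$ in $c$ or lies in the same cluster. In the second case $x_j$ and $x_{j\pm 1}$ are the two extremes of a filling, and so $x_j$ has a neighbour whose label lies on the same side as that of $x_{j \pm 1}$.

\begin{lemma} \label{lemma:filling}
If $x \ne y$ are vertices of a finite component $c$ of $\Gamma_i$, then there is a filling of $c$ from $x$ to $y$.
\end{lemma}

\begin{proof}
We use descending induction on $i$. Label $x$ by $0$ and $y$ by $1$, and fill their cluster if they lie in the same one. By $(*)$, deleting a vertex leaves $c$ connected. By Lemma \ref{lemma:ear}, we can therefore use ears until all of $c$ is labelled. Every new label lies in $(0,1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:order}]
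Whenever new labels are needed, we choose their order uniformly from the finitely many permitted orders, and take their values to be independent uniform samples from the relevant interval, arranged in that order. All labels are then almost surely distinct, and the construction below has invariant law.

We label the infinite components of $\Gamma_i$ by descending induction on $i$. At level $i$, the infinite clusters are already labelled. Declare each finite cluster in an infinite component to be a \textit{seed}, independently with probability $\varepsilon$, where we may assume $\varepsilon<1$. Label each seed by a filling, or by a single number, in $[0,1]$. If $c$ is an infinite component and $x \in c$, then all components of $c-x$ are infinite by $(*)$. So almost surely each of them contains a labelled vertex.

We now run a sequence of independent rounds. In each round, every embedded path of length $r \ge 2$ in the graphs $c^+$ is \textit{proposed} independently with probability $q_r \in (0,\frac12)$. These graphs have bounded degree, so we can choose the $q_r$ such that the expected number of proposed paths through each vertex is finite. A proposed path is \textit{isolated} if no finite cluster meets both it and another proposed path. In each round, we use all isolated paths which are ears. They do not interfere with one another.

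The limiting labelling is admissible. If it omitted a vertex then, by Lemma \ref{lemma:ear}, it would have an ear. This path would be an ear in all sufficiently late rounds, since the condition involves only finitely many vertices. But each path is proposed and isolated with a fixed positive probability in each round, and so almost surely in infinitely many rounds. There are countably many paths, and so almost surely every vertex of every infinite component is labelled.

A vertex in a finite cluster is $i$-regular unless its cluster is a seed, and a vertex in an infinite cluster is $i$-regular whenever it is $(i+1)$-regular. This proves (ii). Finally, label the finite components of $\Gamma_1$ by random fillings. Every finite component of every $\Gamma_i$ is now labelled by a filling, which proves (i).
\end{proof}

\section{Pieces of positive curvature} \label{s:curv}

\subsection{The curvature inequality}

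A \textit{diagram} over $X$ is a finite $2$-complex $B$ with a map to $|X|$ which sends edges to edges, and faces to non-degenerate faces, identifying their boundary paths. Let $d_B(\sigma)$ be the number of faces of $B$ over $\sigma$. The corners of $B$ inherit coefficients from $X$.

A vertex of $B$ over $v$ is \textit{flat} if it has valence at least two and its half-edges $y$ can be assigned elements $b_y \in A_v$ such that $b_{y'} = b_y a$ whenever there is a corner from $y$ to $y'$ with coefficient $a$. Define
\[ \chi_\flat(B) = \#\{\text{flat vertices}\} - \#\{\text{edges}\} + \#\{\text{faces}\}. \]

Let $P \sqcup Q$ be a partition of the sides in $X_1$ of an edge $e$, with respect to the weighting $d = d_B$. Let $\cut(P,Q)$ be the number of edges of $B$ over $e$ which have both a side over $P$ and a side over $Q$. Let $d(P)$ be the largest weight of a face with a side in $P$, with $d(\emptyset)=0$. We say that $B$ is \textit{tight} if:
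\begin{enumerate}[\normalfont (T1)]
\item For each vertex $v$, the graphs $\Gamma_i = \Lk_i(v)$ satisfy $(*)$.
\item For each edge and each partition as above, $\cut(P,Q) \ge \min\{d(P),d(Q)\}$.
\end{enumerate}

\begin{thm} \label{thm:inequality}
If $B$ is a tight diagram, then
\[ \chi_\flat(B) \le \sum_{i \ge 1} \ \sum_{D \text{ of level } i} \kappa(D), \]
where $D$ runs over the pieces of $(X,d_B)$.
\end{thm}

\begin{proof}
Apply Proposition \ref{prop:order} at each vertex $v$. A vertex $h = (b,e)$ of $\Lk_1(v)$ determines a random partition $P_h \sqcup Q_h$ of the sides of $e$ in $X_1$, according to whether the corresponding edge of the link leads to a smaller or a larger label. Its law does not depend on $b$. By (T2),
\begin{equation} \label{eq:cut}
\cut(P_h,Q_h) \ge \min\{d(P_h),d(Q_h)\} = \#\{ i : \text{$h$ is $i$-regular} \}.
\end{equation}

For a half-edge $y$ of $B$ over $e$, let $h(y) = (b_y,e)$, where we take $b_y=1$ at vertices which are not flat. Call $y$ \textit{mixed} if its edge has sides over both $P_{h(y)}$ and $Q_{h(y)}$. By invariance, the expected number of mixed half-edges over a half-edge $e$ of $X_1$ is the expectation of $\cut(P_{(1,e)},Q_{(1,e)})$.

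At a flat vertex, at least two half-edges are not mixed. This is clear if the vertex has no corners. Otherwise, among the half-edges which belong to a corner, choose one for which $h(y)$ has least label and one for which it has greatest label. Corners map to edges of the link, whose ends have distinct labels. So these two half-edges are distinct, and neither is mixed.

Let $B$ have $E$ edges and $V_\flat$ flat vertices, and let $X_i$ have $E_i$ edges. A finite component $c$ of $\Lk_i(v)$ has $|A_c|$ vertices over each of its half-edges, and two vertices in total which are not $i$-regular. So the probabilities that $(1,e)$ is not $i$-regular, summed over these half-edges $e$, add up to $2/|A_c|$. Taking expectations in \eqref{eq:cut} and summing over all half-edges gives
\[ 2E - 2V_\flat \ \ge\ \sum_{i \ge 1} \Bigl( 2(1-\varepsilon)E_i - \sum_c \frac{2}{|A_c|} \Bigr), \]
where $c$ runs over the vertices of the pieces of level $i$. Since $B$ has $\sum_i f_i$ faces, the result follows by letting $\varepsilon \to 0$.
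\end{proof}

\subsection{Unfolding and splitting}

We say that $X'$ is \textit{equivalent} to $X$ if $|X'| \simeq |X|$, the two have the same non-trivial vertex groups, and there is an isomorphism $\pi_1(X') \cong \pi_1(X)$ compatible with these groups up to conjugacy. We will now show that a failure of (T1) or (T2) leads to an equivalent orbicomplex of smaller complexity. The first move is a form of Whitehead's cut vertex argument (see \cite{St99}).

\begin{lemma}[Unfolding] \label{lemma:unfold}
If {\normalfont (T1)} fails for $(X,d)$, then there is an equivalent orbicomplex $X'$, with the same group $F(X)$ and the same relators, such that $(X',d)$ has smaller complexity.
\end{lemma}

\begin{proof}
There is a component $c$ of some $\Lk_i(v)$ and a vertex $h$ such that $c-h$ is disconnected and has a finite component $W$. Choose these with $W$ as small as possible, and translate so that $h = (1,e)$.

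No vertex $x \in W$ is a cut vertex of $c$, since a component of $c-x$ not containing $h$ would be properly contained in $W$. Every translate of $h$ is a cut vertex of its component, and so $W$ is a component of $\Lk_i(v) - A_v h$. As $h$ is the only vertex outside $W$ which is adjacent to $W$, the stabiliser of $W$ is trivial. Hence the translates of $W$ are disjoint. After a change of coordinates, we have $W = \{1\} \times \Omega$ for a set $\Omega$ of half-edges with $e \notin \Omega$.

Move the half-edges in $\Omega$ to a new vertex $v'$ with trivial group. Then add an edge $e'$ from $v'$ to the terminal vertex of $e$ (which is now $v'$ if $\bar e \in \Omega$). Folding $e'$ onto $e$ identifies the distinct vertices $v'$ and $v$ and recovers the original graph. So it is a homotopy equivalence and induces an isomorphism $F(X') \cong F(X)$.

A corner of $X_i$ which involves a half-edge in $\Omega$ has trivial coefficient, and its other half-edge lies in $\Omega \cup \{e\}$. The words of $X_i$ therefore lift to reduced words of the same length: we move a side from $e$ to $e'$ exactly when the corresponding edge at $h$ leads into $W$. Both $e$ and $e'$ are used, since $c-h$ is disconnected. Hence $s_i$ decreases, $s_j$ does not increase for $j > i$, and the $f_j$ are unchanged.
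\end{proof}

Now suppose that (T2) fails for a diagram $B$ and a partition $P \sqcup Q$ at $e$. Form $X'$ by replacing $e$ with parallel edges $e_1$, $e_2$ and a new face with word $e_1 \bar e_2$. Put the sides in $P$ on $e_1$ and all other sides on $e_2$. Form $B'$ by replacing each edge counted by $\cut(P,Q)$ with a bigon in the same way. Send each remaining edge over $e$ to $e_1$ if it has a side over $P$, and to $e_2$ otherwise. Then $X'$ is equivalent to $X$, and $B' \simeq B$ is a diagram over $X'$.

\begin{lemma}[Splitting] \label{lemma:split}
The complexity of $(X',d_{B'})$ is smaller than that of $(X,d_B)$.
\end{lemma}

\begin{proof}
Let $i = \min\{d(P),d(Q)\}$. The new face has weight $\cut(P,Q) < i$, so $f_j$ is unchanged for $j \ge i$. Both $e_1$ and $e_2$ lie in $X'_i$, and at most one of them lies in $X'_j$ for $j>i$. Hence $s_i$ decreases by one and $s_j$ is unchanged for $j > i$.
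\end{proof}

\subsection{Existence of positive pieces}

Let $d$ be a weighting. A \textit{$d$-family} is a finite sequence of elements of $F(X)$, each given as a conjugate of some $r_\sigma^{\pm 1}$, in which each face $\sigma$ is used at most $d(\sigma)$ times. We consider two situations.

\begin{enumerate}[\normalfont (I)]
\item Suppose the vertex groups embed in $\pi_1(X)$, and $g \in \pi_1(X)$ has prime order and is not conjugate into a vertex group. We say that $d$ \textit{carries $g$} if there is a finitely generated subgroup $U \le F(X)$, with image $\langle g \rangle$ in $\pi_1(X)$, which contains a $d$-family spanning $H_1(U;\Q)$.
\item We say that $d$ \textit{carries a collapse} if the product of some $d$-family is non-trivial in $F(X)$ and conjugate into a vertex group.
\end{enumerate}

Every $g$ as in (I) is carried by some weighting. Indeed, if $g$ has order $p$ and $u \in F(X)$ is a lift, then $u^p$ is a product of conjugates of the $r_\sigma^{\pm 1}$, and we let $U$ be generated by $u$ and these conjugates. Similarly, if a vertex group does not embed in $\pi_1(X)$, then some weighting carries a collapse.

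\begin{thm} \label{thm:piece}
Suppose $(X,d)$ carries $g$ (respectively a collapse), and that no equivalent orbicomplex has a weighting of smaller complexity which does so. Then $(X,d)$ has a piece $D$ with $\kappa(D) > 0$.
\end{thm}

\begin{proof}
A degenerate face of positive weight is such a piece, so assume there are none. In each case we will construct a diagram $B$ with $\chi_\flat(B) \ge 1$ and $d_B \le d$ such that $d_B$ carries $g$ (respectively a collapse), as does $d_{B'}$ for any splitting $B'$. Minimality then gives $d_B = d$, and $B$ is tight by Lemmas \ref{lemma:unfold} and \ref{lemma:split}. The result follows from Theorem \ref{thm:inequality}.

(I) A non-trivial element of $U$ which is conjugate into a vertex group would map to a generator of $\langle g \rangle$, contrary to hypothesis. So $U$ acts freely on the Bass--Serre tree of $F(X)$. The quotient of its minimal subtree is a finite connected graph, with fundamental group $U$, whose vertices have valence at least two. The axis of each member of the $d$-family projects to a closed path which reads the word of the corresponding face. Attach faces along these paths to obtain $B$. Lifting each vertex to the tree provides elements $b_y$ which show that it is flat. Since $b_1(B) = 0$, we have $\chi_\flat(B) = \chi(B) \ge 1$.

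Up to conjugacy, the inclusion $U \to F(X)$ is obtained by reading edge paths in $B$ and inserting $b_y^{-1}b_{y'}$ at each turn from $y$ to $y'$. In a splitting $B'$, give both edges of each new bigon the old elements $b_y$. The same rule defines a homomorphism from the fundamental group of the $1$-skeleton of $B'$ to $F(X')$. Since $B' \simeq B$, its image and the boundaries of the faces of $B'$ show that $d_{B'}$ carries $g$.

(II) We use Howie's spherical diagrams \cite{Ho83}. Choose a shortest $d$-family as in the definition, say of length $N \ge 1$. Realise the graph of groups by a graph of spaces. There is a map to this space from a sphere with $N+1$ open discs removed, such that $N$ of the boundary circles read the words of faces and the last reads a non-trivial element of a vertex group. Make the map transverse to the midpoints of the edges. Let $\Delta$ be the union of the first $N$ discs and the arcs in the preimage of the midpoints.

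Suppose $\Delta$ is disconnected. Then some simple closed curve, disjoint from all the discs and from the preimage of the midpoints, has some of the $N$ discs on each side. It represents an element of a vertex group. If this element is non-trivial, then the side away from the last disc gives a shorter family. If it is trivial, then capping off that side gives a shorter family. So $\Delta$ is connected.

The cell structure dual to $\Delta$ is a diagram $B$ homeomorphic to $S^2$. The product of the coefficients around a vertex is trivial, except at one vertex where it is non-trivial. The vertices with trivial product have valence at least two, since the words are reduced, and so they are flat. Hence $\chi_\flat(B) = 1$. Conversely, a spherical diagram with these properties expresses its exceptional product as a product of conjugates of the $r_\sigma^{\pm 1}$, one for each face. Splitting preserves the sphere and the products around its vertices, and so $d_B$ and $d_{B'}$ each carry a collapse.
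\end{proof}

\section{Deficiency of free products} \label{s:def}

Let $G = G_1 * \cdots * G_k$, where $k \ge 0$ and the $G_j$ are non-trivial finitely generated abelian groups. Let $z(G)$ be the number of factors which are torsion-free. An orbicomplex $X$ with $\pi_1(X) \cong G$ is \textit{adapted} if each vertex group maps injectively into $G$, with image trivial or conjugate into a factor. The aim of this section is to prove the following.

\begin{thm} \label{thm:deficiency}
If $X$ is adapted, then $\chi(X) \ge 1 - z(G)$. In particular, $\Def(G) \le z(G)$.
\end{thm}

Call a factor \textit{marked} if some non-trivial vertex group is conjugate into it. We begin with the case where there are enough marked factors.

\begin{lemma} \label{lemma:marked}
If $X$ is adapted and every factor with torsion is marked, then $\chi(X) \ge 1-z(G)$.
\end{lemma}

\begin{proof}
For each marked factor, choose a vertex group which marks it. These belong to distinct vertices. Choose a character $\theta : G \to \C^\times$ which is non-trivial on each factor and on each chosen vertex group. We compare spaces $Z^1$ of crossed homomorphisms with values in $\C_\theta$, noting that $Z^1$ takes free products to direct sums.

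On an abelian group, a crossed homomorphism $f$ satisfies $(\theta(a)-1)f(b) = (\theta(b)-1)f(a)$. So $Z^1$ is one-dimensional if $\theta$ is non-trivial on the group, and hence $\dim Z^1(G) = k$. If $X$ has $V$ vertices, $E$ edges and $N$ faces, then similarly $\dim Z^1(F(X)) \ge (k - z(G)) + (E-V+1)$. A crossed homomorphism on $F(X)$ which vanishes on the $N$ relators descends to $G$. Hence
\[ k \ge k - z(G) + E - V + 1 - N = k - z(G) + 1 - \chi(X). \qedhere \]
\end{proof}

\begin{lemma} \label{lemma:kurosh}
Let $X$ be adapted and let $Y \subseteq X$ be a connected subcomplex. Then $Y$ can be replaced, using a map which is injective on vertex groups, so that the result $X'$ is adapted, $\pi_1(X') \cong \pi_1(X)$ and $\chi(X') \le \chi(X) - \chi(Y) + 1$.
\end{lemma}

\begin{proof}
Let $H$ be the image of $F(Y)$ in $G$, and let $T$ be the Bass--Serre tree of the free product $G$. Each vertex group fixes a vertex of $T$. So there is an equivariant map from the Bass--Serre tree of $F(Y)$ to $T$ which sends vertices to vertices and edges to geodesics. Its image is a subtree on which $H$ acts cocompactly. Let $\Theta$ be the quotient graph of groups, so that $F(\Theta) = H$ and $\chi(\Theta) \le 1$.

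Replace $Y$ by $\Theta$. Then $F(X')$ is obtained from $F(X)$ by killing the kernel of $F(Y) \to H$. This kernel contains the relators of $Y$ and is trivial in $G$, and so $\pi_1(X') \cong G$. The inequality follows from \eqref{eq:replace}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deficiency}]
Suppose there is a counterexample. Since finitely generated abelian groups are Noetherian, we can assume that the theorem holds for every proper quotient of $G$ obtained by taking quotients of the factors. Consider the counterexamples for $G$ with the greatest number of marked factors. By Lemma \ref{lemma:marked}, each has an element $g$ of prime order in an unmarked factor, and $g$ is not conjugate into a vertex group. Choose such $X$ and $g$, together with a weighting $d$ which carries $g$, so that the complexity is least.

By Theorem \ref{thm:piece}, there is a piece $D$ with $\kappa(D)>0$. Detach its non-singular vertices. Let $\beta = \chi(D)-1$, and suppose that the $m$ singular vertices of $D$ map onto $n$ vertices of $X$. Then $\chi(\bar D) = \beta + 1 - (m-n)$.

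Suppose first that $1 \le n \le \beta$. Let $G'$ be obtained from $G$ by killing the groups at these $n$ vertices. This is a proper quotient in which at most $n$ factors have changed, and so $z(G') \le z(G)+n$. Replacing every vertex group by its image in $G'$ gives an adapted orbicomplex for $G'$. The coefficients of $D$ are now trivial so, before reducing its words, we can detach its remaining vertices to make it a subcomplex. Applying Lemma \ref{lemma:kurosh} to this subcomplex gives an adapted $X'$ with
\[ \chi(X') \le \chi(X) - \beta < 1 - z(G) - n \le 1 - z(G'). \]
This contradicts the choice of $G$.

Otherwise $n=0$ or $n \ge \beta+1$. By Lemma \ref{lemma:count}, we then have $m - n \le \beta$ and so $\chi(\bar D) \ge 1$. Applying Lemma \ref{lemma:kurosh} to $\bar D$ gives another counterexample $X'$ for $G$. Marked factors remain marked and so, by maximality, the factor containing $g$ remains unmarked. The relators of $D$ are trivial in $F(X')$, so the image of $U$ shows that the restriction of $d$ still carries $g$. Its complexity is smaller by Lemma \ref{lemma:crush}, which is a contradiction.

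The last statement follows by taking $X$ to be a presentation complex with trivial vertex group.
\end{proof}

\section{A Freiheitssatz for free products} \label{s:frei}

We say that a vertex group of $X$ is \textit{bad} if it does not embed in $\pi_1(X)$. We will prove the following more detailed version of Theorem \ref{thm:C}.

\begin{thm} \label{thm:frei}
An orbicomplex $X$ has at most $2b_2(X)$ bad vertex groups. If its vertex groups are torsion-free, then it has at most $b_2(X)$.
\end{thm}

\begin{remark}
The case $b_2(X)=0$ says that non-singular systems of equations over arbitrary groups are solvable. This was conjectured by Howie \cite{Ho81} and first proved in \cite{OA26b}. We do not use that result. We need only the case of finite groups, due to Gerstenhaber--Rothaus \cite{GR62}: if $A$ is finite and the exponent sum matrix of $w_1, \dots, w_n \in A * F(y_1, \dots, y_n)$ in the $y_j$ has non-zero determinant, then $A$ embeds in the quotient by the $w_j$.
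\end{remark}

The following deals with the case of equality in Lemma \ref{lemma:count}. Its last step combines the degree argument of \cite{GR62} with circle symmetry, which was used in a similar way in \cite{Ho02}.

\begin{lemma} \label{lemma:extremal}
Let $D$ be a piece with $\kappa(D)>0$, $b_1(D)=0$ and exactly $2\beta+1$ singular vertices, where $\beta = \chi(D)-1$. Then there is a homomorphism $\varphi : \pi_1(D) \to Q$ which is injective or trivial on each vertex group, and is not trivial on all of them.
\end{lemma}

\begin{proof}
The condition $\kappa(D) > 0$ says that $\sum (\frac12 - \frac{1}{|A_c|}) < \frac12$, where the sum is over the singular vertices. So their groups are finite and at most two have order greater than $2$. If two do, then their orders are $(3,3)$, $(3,4)$ or $(3,5)$.

If $\beta=0$, then $|D|$ is rationally acyclic and the only non-trivial vertex group embeds in $\pi_1(D)$ by \cite{GR62}. So assume $\beta \ge 1$.

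Summing coefficients defines a map $\partial : H_2(|D|;\Z) \cong \Z^\beta \to \bigoplus A_c^{\ab}$, whose cokernel embeds in $\pi_1(D)^{\ab}$. Hence any homomorphism from $\bigoplus A_c^{\ab}$ to an abelian group which kills the image of $\partial$ extends to $\pi_1(D)$, after embedding the target in a divisible group. If more than $\beta$ of the $A_c$ have the same prime order $p$, then there is a non-zero such homomorphism to $C_p$ which is trivial on the other vertex groups. Since at least $2\beta-1$ of the groups have order two, this leaves only the case where $\beta=1$ and the groups are $C_2$, $C_3$ and a group $A$ of order $n \in \{4,5\}$.

Let $\zeta$ generate $H_2(|D|;\Z)$ and write $\partial \zeta = (a,b,c) \in C_2 \times C_3 \times A$. If a coordinate is trivial, use the projection onto that factor. If not, and $c$ has order two, use the map to $A$ which is the identity on $A$, sends $a$ to $c$ and kills $C_3$. We may therefore assume that $a$, $b$ and $c$ generate the three groups. Then
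\[ \pi_1(D) = \langle a,b,c,y_1, \dots, y_s \mid a^2, b^3, c^n, R_0, \dots, R_s \rangle, \]
where the $R_j$ correspond to the faces. The vector $\zeta = (\zeta_0, \dots, \zeta_s)$ is primitive. So, after multiplying the $R_j$ by powers of $a^2$, $b^3$ and $c^n$, we can assume that $\prod R_j^{\zeta_j} = abc$ in the abelianised free group. The exponent sum matrix of the $R_j$ in the $y_l$ has left kernel spanned by $\zeta$. It follows that the square exponent sum matrix in $c,y_1, \dots, y_s$ has determinant $\delta \ne 0$.

View $\SU(2)$ as the unit quaternions and let $S^1$ be the subgroup of complex numbers. Set $a = e^{i\pi/2}$, and let $b_t$ be a path of conjugates of $e^{i\pi/3}$ from $b_0 = e^{i\pi/3}$ to $b_1 = e^{-i\pi/3}$. The maps
\[ \Phi_t : \SU(2)^{s+1} \to \SU(2)^{s+1}, \quad (c,y) \mapsto (R_j(a,b_t,c,y))_j \]
have degree $\pm\delta$ \cite{GR62}. We claim that, for some $t$, there is a solution of $\Phi_t = 1$ with $\operatorname{Re}(c) = \cos(\pi/n)$.

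Suppose not. Then the local degrees of $\Phi_t$ over $1$ on the open sets
\[ O_+ = \{\operatorname{Re}(c) > \cos(\pi/n)\}, \quad O_- = \{\operatorname{Re}(c) < \cos(\pi/n)\} \]
are independent of $t$ and sum to $\pm\delta$. The maps $\Phi_0$ and $\Phi_1$ commute with conjugation by $S^1/\{\pm 1\}$, which acts freely outside $(S^1)^{s+1}$. A solution in $(S^1)^{s+1}$ satisfies $ab_tc=1$. For $t=0$ this gives $\operatorname{Re}(c) = \cos(5\pi/6)$, so the solution lies in $O_-$. For $t=1$ it gives $\operatorname{Re}(c) = \cos(\pi/6)$, so the solution lies in $O_+$.

Hence the circle acts freely near the solutions of $\Phi_0=1$ in $O_+$. There we can view $\Phi_0$ as an equivariant map to the Lie algebra. For each prime $p$, it descends to a section of an oriented bundle over the quotient by $C_p$, and so its local degree is divisible by $p$. Thus the local degree on $O_+$ is zero. The same argument for $\Phi_1$ shows that the local degree on $O_-$ is zero. This contradicts $\delta \ne 0$ and proves the claim.

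Projecting such a solution to $\SO(3)$ gives a representation of $\pi_1(D)$ in which $a$, $b$ and $c$ have orders $2$, $3$ and $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frei}]
Let $\lambda = 2$ in general and $\lambda=1$ in the torsion-free case. A bad vertex group remains bad when further relations are imposed. So we can kill the vertex groups which are not bad, and add faces to make $b_1(X)=0$ without changing $b_2(X)$. It therefore suffices to rule out orbicomplexes with $b_1(X)=0$ which have $k > \lambda(\chi(X)-1)$ non-trivial vertex groups, all of them bad. Note that $\chi(X) \ge 1$ and so $k \ge 1$.

Choose such a counterexample with $\chi(X)$ least and then, together with a weighting which carries a collapse, with least complexity. By Theorem \ref{thm:piece}, there is a piece $D$ with $\kappa(D)>0$. Detach its non-singular vertices. As before, let $\beta = \chi(D)-1$ and suppose that its $m$ singular vertices map onto $n$ vertices of $X$.

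Form $X'$ by killing the groups at these $n$ vertices, detaching the remaining vertices of $D$, and replacing $D$ by a point. Then $b_1(X')=0$, $\chi(X') = \chi(X) - \beta$ and $X'$ has $k-n$ non-trivial vertex groups, all bad. So $X'$ is a counterexample if $n \le \lambda\beta$. For $\beta \ge 1$, this contradicts the minimality of $\chi(X)$. For $\beta=0$, we have $n=0$, so the weighting still carries a collapse and Lemma \ref{lemma:crush} gives a contradiction. By Lemma \ref{lemma:count}, this proves the torsion-free case and leaves only the case where $\lambda=2$ and $n=m=2\beta+1$.

If $b_1(D)>0$, repeat this construction but replace $D$ by a circle, using a map which is surjective on fundamental groups. This lowers the Euler characteristic by $\beta+1$. Since $n \le 2(\beta+1)$, we again obtain a smaller counterexample.

So $b_1(D)=0$. Let $\varphi : \pi_1(D) \to Q$ be as in Lemma \ref{lemma:extremal}, which we may take to be surjective. Since $n=m$, the singular vertices $c$ of $D$ lie over distinct vertices $v$ of $X$. Let $Q'$ be obtained from $Q$ by amalgamating $A_v$ along $A_c$ for each singular $c$ at which $\varphi$ is injective. Sending the other $A_v$ to the identity extends $\varphi$ to $\pi_1(\bar D) \to Q'$. Use this to replace $\bar D$ by a single vertex with group $Q'$.

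The new vertex group is bad, since it contains one of the old bad groups. The result has $b_1=0$, Euler characteristic $\chi(X)-\beta$ and $k-2\beta$ non-trivial vertex groups, all bad. So it is a counterexample, and $\beta=0$ by minimality. But then $m=1$ and the replacement is injective on vertex groups. The weighting therefore still carries a collapse, and Lemma \ref{lemma:crush} gives a final contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Each failure of injectivity is witnessed by an equation involving finitely many elements, and so we can assume that the $A_j$ are countable. Let $X$ be a tree with vertex groups $A_1, \dots, A_k$ and one face for each of the $b$ elements. Then $\pi_1(X) \cong G$ and $b_2(X) = b$, and so Theorem \ref{thm:frei} applies.
\end{proof}

\section{Example: Free products of the groups $C_n \times \Z$} \label{s:example}

We now return to the group $G = F/R$ of Theorem \ref{thm:A}. Let $s_j, c_j \in R^{\ab}$ be the classes of $a_j^{n_j}$ and $t_ja_jt_j^{-1}a_j^{-1}$. The following is a case of the phenomenon studied in \cite{GL08}, and we include a proof since we need explicit generators.

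\begin{lemma} \label{lemma:module}
The $\Z G$-module $R^{\ab}$ is generated by the $k+1$ elements
\[ u_j = s_j + (1-a_j)c_j \quad (1 \le j \le k), \qquad c = c_1 + \cdots + c_k. \]
\end{lemma}

\begin{proof}
Let $N_j = 1 + a_j + \cdots + a_j^{n_j-1}$. We have $a_js_j = s_j$, and expanding $(t_ja_jt_j^{-1})^{n_j}$ gives $N_jc_j = (t_j-1)s_j$. Let $M$ be the quotient of $R^{\ab}$ by the submodule generated by the $u_j$. It is generated by the $c_j$.

Since $N_ju_j = n_js_j$, we have $n_js_j=0$ in $M$. Hence $n_j(1-a_j)c_j = 0$ and $n_jN_jc_j=0$, which together give $n_j^2c_j=0$ in $M$. As the $n_j$ are pairwise coprime, each $c_j$ is an integer multiple of $c$ in $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We have $z(G)=0$, and so $\Def(G) \le 0$ by Theorem \ref{thm:deficiency}. The given presentation has $2k$ generators and $2k$ relators. Hence $\Def(G)=0$ and $d_F(R)=2k$.

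By Hopf's formula, the coinvariants of $R^{\ab}$ are
\[ R/[F,R] \cong \Z^k \oplus H_2(G;\Z) \cong \Z^k \oplus \Z/(n_1 \cdots n_k), \]
and this group needs $k+1$ generators. So $d_G(R^{\ab}) = k+1$ by Lemma \ref{lemma:module}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $k=r+1$ and let $Y$ be the presentation complex, so that $\chi(Y)=1$. The image of $\partial_2 : C_2(\wt Y) \to C_1(\wt Y)$ is isomorphic to $R^{\ab}$. Let $\hat s_j, \hat c_j$ be the cellular basis of $C_2(\wt Y)$, and define $\hat u_j$ and $\hat c$ by the formulas in Lemma \ref{lemma:module}. Then $\hat u_1, \dots, \hat u_k, \hat c, \hat c_2, \dots, \hat c_k$ is also a basis. Let $L$ be the span of its first $k+1$ elements.

By Lemma \ref{lemma:module}, there are cycles $\xi_j \in \hat c_j + L$ for $2 \le j \le k$. They form a basis for a free complement $L' \cong \Z G^r$ to $L$. Let $X$ be obtained from $Y$ by attaching $r$ three-cells along the classes $\xi_j \in H_2(\wt Y) \cong \pi_2(Y)$. Then $X$ is a D2 complex with $\pi_1(X) \cong G$ and $\chi(X) = 1-r$.

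Since $\Def(G)=0$, every finite $2$-complex with fundamental group $G$ has Euler characteristic at least one. So, if $X \vee mS^2$ is homotopy equivalent to a finite $2$-complex, then $m \ge r$.

Conversely, identify $L'$ with the summand of $\pi_2(X \vee rS^2)$ generated by the new spheres. Alter the inclusion $Y \to X \vee rS^2$ on the $2$-cells by the cochain $C_2(\wt Y) = L \oplus L' \to L'$ given by projection. The resulting map induces the identity on $\pi_1$ and an isomorphism
\[ \pi_2(Y) \to (\pi_2(Y)/L') \oplus L' = \pi_2(X \vee rS^2). \]
Both universal covers have no homology above degree two, and so it is a homotopy equivalence. Hence $X \vee mS^2 \simeq Y \vee (m-r)S^2$ for all $m \ge r$.
\end{proof}

\end{document}
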